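\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}
\newtheorem*{question}{Question}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb F_2}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cM}{\mathcal M}
\newcommand{\fV}{\mathfrak V}
\newcommand{\fW}{\mathfrak W}
\newcommand{\fU}{\mathfrak U}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fz}{\mathfrak z}
\newcommand{\bi}{\boldsymbol i}
\newcommand{\mon}[1]{\langle #1\rangle}
\newcommand{\tr}{\operatorname{tr}}

\title{An explicit limit variety of groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A limit variety is a variety which has no finite basis of laws, although each of its proper subvarieties has one. Limit varieties of groups exist by Zorn's lemma, and Olshanskii asked for an explicit example. We show that a certain group of triangular $3\times3$ matrices, soluble and of exponent $8$, generates a limit variety. The proper subvarieties are treated by cancellation of leading terms along well-quasi-orderings of monomials, a method modelled on the Aschenbrenner--Hillar proof of the finite generation of symmetric ideals. As an application, we exhibit a polycyclic subgroup of $GL_4(\Z)$ whose laws have no finite basis.
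\end{abstract}

\maketitle

\section{Introduction}

Much of the theory of varieties of groups has grown around the finite basis problem. The laws of a group follow from finitely many of them if the group is nilpotent \cite{Lyndon}, finite \cite{OP}, metabelian \cite{Cohen}, or nilpotent-by-abelian \cite{Kras}. In 1970, Olshanskii, Adian and Vaughan-Lee \cite{Olsh,Adian,VL1} showed that this fails for groups in general. The present article concerns the boundary between the two kinds of behavior.

A \emph{limit variety} is a variety that is not finitely based, all of whose proper subvarieties are finitely based. By Zorn's lemma, every variety without a finite basis contains one. This argument does not identify any such variety, and Olshanskii asked for an explicit example, given either by laws or by a generating group \cite[Problem 4.46(a)]{Kourovka}. We give one by a generating group.

Let $\Lambda$ be the associative unital $\F$-algebra generated by $x_1,x_2,\dots$, subject to the conditions that the elements $e_i:=1+x_i^2$ are central and that
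\begin{equation}\label{rels}
e_i^2=0,\qquad x_ix_j=(1+e_ie_j)\,x_jx_i\qquad(i,j\ge1).
\end{equation}
The $x_i$ generate a group $H$ of units of $\Lambda$. Put
\[
G=\left\{\begin{pmatrix}1&a&c\\0&h&b\\0&0&1\end{pmatrix}: h\in H,\ a,b,c\in\Lambda\right\},
\]
and let $\fV$ be the variety generated by $G$. The group $G$ is soluble, locally finite, and of exponent $8$.

\begin{thm}\label{main}
The variety $\fV$ is a limit variety.
\end{thm}

The proof also produces a very small infinite group without a finite basis of laws. Let $D_8\subseteq GL_2(\Z)$ be the group of the eight signed permutation matrices.

\begin{thm}\label{poly}
Let $P\subseteq GL_4(\Z)$ consist of the block matrices of the shape displayed above, where now $h\in D_8$, $a$ is a row and $b$ a column in $\Z^2$, and $c\in\Z$. Then the laws of $P$ have no finite basis.
\end{thm}

The group $P$ is polycyclic, being an extension of a finitely generated nilpotent group of class $2$ by $D_8$. Thus Krasil'nikov's theorem \cite{Kras}, which covers supersoluble groups and connected soluble linear groups, does not extend to all polycyclic groups or to all linear groups. We know of no earlier counterexample in either class.

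Newman \cite{Newman} proved that there are infinitely many limit varieties of groups, and Kozhevnikov \cite{Kozh} that there are continuum many. Both proofs are non-constructive. Explicit limit varieties are known for other structures, such as monoids \cite{Jackson}. The closest predecessor of Theorem~\ref{main} known to us is the limit variety of bigroups found by Gupta and Krasilnikov \cite{GK2}. For groups themselves, no example has been given as far as we know. See \cite{GK3,Drensky} for surveys of the finite basis problem.

Our method comes from the work of Aschenbrenner and Hillar \cite{AH} on symmetric ideals. They compare two monomials by asking whether some symmetry, followed by a multiplication, takes the first to the second while keeping all smaller monomials smaller. Finite generation follows once Higman's lemma shows that this relation is a well-quasi-ordering. We apply this idea to sections of a relatively free group. On central sections no multiplication is available, and substitutions that duplicate variables take its place. The use of Higman's lemma for group laws goes back to Cohen \cite{Cohen} and was developed in \cite{BN,Kras}. The negative half of the proof also has ancestors. Laws involving long products of squares are due to Bryant \cite{Bryant} and Kleiman \cite{Kleiman}. Quadratic expressions that become additive in characteristic $2$ underlie the examples of Vaughan-Lee \cite{VL2} and of Gupta and Krasil'nikov \cite{GK1}. What makes the two halves meet here is the algebra $\Lambda$: it is large enough to support such an example, but every non-zero invariant ideal of it contains a product $e_1\cdots e_k$.

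Section~\ref{sec:order} contains the order-theoretic tools, and Section~\ref{sec:alg} the basic properties of $\Lambda$ and $G$. In Section~\ref{sec:fin} we show that the proper subvarieties of $\fV$ are finitely based, and in Section~\ref{sec:inf} that $\fV$ is not. The last section proves Theorem~\ref{poly}. Throughout, ${}^gh=ghg^{-1}$, $[g,h]=ghg^{-1}h^{-1}$, and $[n]=\{1,\dots,n\}$.

\section{Cancellation Orderings}\label{sec:order}

We first recast the argument of \cite{AH} so that it applies to spanning sets which need not be linearly independent. We then introduce the monomials to be used later.

\subsection{Preliminaries}
Let $L$ be a vector space over $\F$ and $\Omega$ a set of linear maps $L\to L$. A \emph{system of monomials} for $L$ consists of disjoint finite totally ordered sets $\cM_1,\cM_2,\dots$ and a map $t\mapsto\mon t$ from their union to $L$, such that $L=\bigcup_nL_n$, where $L_n$ is the span of the $\mon t$ with $t\in\cM_n$. For $t\in\cM_n$, let $L_{<t}$ be the span of the $\mon s$ with $s\in\cM_n$, $s<t$.

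\begin{defn}
The \emph{cancellation relation} is defined by $t\preceq t'$ if there is $\omega\in\Omega$ with
\[
\omega\mon t\in\mon{t'}+L_{<t'}\qquad\text{and}\qquad\omega(L_{<t})\subseteq L_{<t'}.
\]
A sequence $t_1,t_2,\dots$ is \emph{good} if $t_i\preceq t_j$ for some $i<j$.
\end{defn}

\begin{prop}\label{acc}
If every infinite sequence of monomials is good, then the $\Omega$-stable subspaces of $L$ satisfy the ascending chain condition.
\end{prop}

\begin{proof}
Suppose that $U_1\subsetneq U_2\subsetneq\cdots$ are $\Omega$-stable. For each $i$ choose $n$ such that $U_{i+1}\setminus U_i$ meets $L_n$. Let $t_i$ be the least element of $\cM_n$ for which $\mon{t_i}+L_{<t_i}$ contains an element $u_i$ of $U_{i+1}\setminus U_i$. Take $i<j$ and a map $\omega$ witnessing $t_i\preceq t_j$. Since $\omega u_i\in U_j$, the element $u_j+\omega u_i$ belongs to $U_{j+1}\setminus U_j$. It also belongs to $L_{<t_j}$, hence to $\mon s+L_{<s}$ for some $s<t_j$. This contradicts the choice of $t_j$.
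\end{proof}

\subsection{A refinement of Higman's lemma}
Higman's lemma \cite{Higman} says that in any infinite sequence of words over a finite alphabet, some word is a subsequence of a later one. We need a known refinement; compare \cite{AMM,SS}. A \emph{duplication} is a pair of maps $\iota\colon[n]\to[n']$, $\pi\colon[n']\to[n]$ such that $\iota$ is strictly increasing, $\pi\iota=\mathrm{id}$, and $q\le\iota\pi(q)$ for all $q$. Note that
\begin{equation}\label{dup}
q>\iota(p)\ \Longrightarrow\ \pi(q)>p.
\end{equation}

\begin{lem}\label{higman}
Any infinite sequence of words over a finite alphabet contains a word $a_1\cdots a_n$ and a later word $b_1\cdots b_{n'}$ such that $b_q=a_{\pi(q)}$ for all $q$, for some duplication $(\iota,\pi)$.
\end{lem}

\begin{proof}
We may assume that all the words involve the same set of letters. In each word, underline the last occurrence of every letter. Apply Higman's lemma to the resulting words, over the doubled alphabet, to obtain an embedding $\iota$. Put $\pi(\iota(p))=p$. For $q$ outside the image of $\iota$, let $\pi(q)$ be the last position at which the letter $b_q$ occurs in $a_1\cdots a_n$. Then $\iota\pi(q)$ is the last position of $b_q$ in the second word, so $q\le\iota\pi(q)$.
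\end{proof}

\subsection{Marked monomials}
Fix finite totally ordered sets $T$ and $Q$ and an integer $r\ge1$. A \emph{marked monomial} of length $n$ is a triple
\[
t=(\tau,\bi,v),\qquad\tau\in T,\quad\bi=(i_1,\dots,i_r)\in[n]^r,\quad v\colon[n]\to Q.
\]
Its set of \emph{marks} is $A(t)=\{i_1,\dots,i_r\}$. The \emph{standard ordering} on marked monomials of length $n$ is defined in three steps. If $A(s)\ne A(t)$, then $s<t$ when the largest element of the symmetric difference of $A(s)$ and $A(t)$ lies in $A(t)$. If the marks agree, we compare $(\tau,i_1,\dots,i_r)$ lexicographically. If these agree too, we compare the functions $v$ at the last position where they differ.

\begin{cor}\label{marked}
Any infinite sequence of marked monomials contains a term $t=(\tau,\bi,v)$ and a later term $t'=(\tau,\iota\bi,v\circ\pi)$, where $(\iota,\pi)$ is a duplication with $\pi^{-1}(p)=\{\iota(p)\}$ for all $p\in A(t)$.
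\end{cor}

\begin{proof}
Encode $t$ by the word whose $p$th letter is $(\tau,\{l:i_l=p\},v(p))$, and apply Lemma~\ref{higman}. A letter with non-empty middle component occurs at most once in each word, which gives the last assertion.
\end{proof}

\begin{prop}\label{dupcrit}
Let $L$ have a system of monomials consisting of the marked monomials with their standard ordering. Suppose that for each duplication $(\iota,\pi)$ from $[n]$ to $[n']$ there is $\sigma\in\Omega$ such that, for all $s=(\tau,\bi,v)$ of length $n$:
\begin{enumerate}
\item if $\pi^{-1}(p)=\{\iota(p)\}$ for all $p\in A(s)$, then $\sigma\mon s=\mon{\tau,\iota\bi,v\circ\pi}$;
\item in any case, $\sigma\mon s$ is a sum of monomials of length $n'$ whose marks lie in $\pi^{-1}(A(s))$.
\end{enumerate}
Then the $\Omega$-stable subspaces of $L$ satisfy the ascending chain condition.
\end{prop}

\begin{proof}
By Proposition~\ref{acc}, it is enough to show that $\sigma$ witnesses $t\preceq t'$, for $t$, $t'$ as in Corollary~\ref{marked}. By (1), $\sigma\mon t=\mon{t'}$. Let $s<t$.

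Suppose first that $A(s)=A(t)$. Then (1) applies to $s$ and gives $\sigma\mon s=\mon{s'}$ with $A(s')=A(t')$. The map $\iota$ preserves the lexicographic comparison of tuples. If two functions on $[n]$ differ for the last time at $p$, then by \eqref{dup} their composites with $\pi$ differ for the last time at $\iota(p)$. Hence $s'<t'$.

Otherwise, let $p\in A(t)$ be the largest element of the symmetric difference of $A(s)$ and $A(t)$, and let $B\subseteq\pi^{-1}(A(s))$. Then $\iota(p)\in A(t')\setminus B$. If $q\in B$ and $q>\iota(p)$, then $\pi(q)>p$, so $\pi(q)\in A(t)$ and $q\in A(t')$. Thus every monomial with set of marks $B$ is smaller than $t'$, and (2) gives $\sigma\mon s\in L_{<t'}$.
\end{proof}

\section{The Algebra $\Lambda$ and the Group $G$}\label{sec:alg}

\subsection{A basis}
Let $C=\F[e_1,e_2,\dots]/(e_1^2,e_2^2,\dots)$, and let $E\subseteq C$ be the span of the $e_i$. Every $v\in E$ satisfies $v^2=0$, and $C$ is the exterior algebra of $E$. For $v=\sum v_ie_i\in E$ and a finite set $S$ of indices, write
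\[
x^v=x_1^{v_1}x_2^{v_2}\cdots\quad(v_i\in\{0,1\}),\qquad e_S=\prod_{i\in S}e_i.
\]
A subscript $n$, as in $\Lambda_n$, $H_n$, $C_n$, $E_n$, indicates that only the first $n$ generators are used. Let $\mathfrak D$ be the variety defined by the laws $x^4=1$ and $[x^2,y]=1$. For a group in $\mathfrak D$, the subgroup generated by the squares is central and elementary abelian, and it contains all commutators. Let $\Phi$ be this subgroup of $H$.

\begin{lem}\label{basis}
The group $H$ is free in $\mathfrak D$ on $x_1,x_2,\dots$, and the elements $x^ve_S$ form a basis of $\Lambda$. There is a homomorphism $e\colon H\to E$ with $e(x_i)=e_i$ and kernel $\Phi$, and $h^2=1+e(h)$ for all $h\in H$. Moreover, $\Lambda$ is the quotient of $\F H$ by the ideal generated by the elements
\[
\rho(g,h)=1+g^2+h^2+(gh)^2\qquad(g,h\in H).
\]
\end{lem}

\begin{proof}
Let $H^*$ be free in $\mathfrak D$ on the $x_i$, and let $\Phi^*$ be generated by its squares. The $x_i^2$ and the $[x_i,x_j]$ with $i<j$ form a basis of $\Phi^*$, as one sees by mapping onto the cyclic group of order $4$ and onto $D_8$. Also $H^*/\Phi^*\cong E$. Define $\Phi^*\to C^\times$ by
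\[
x_i^2\mapsto1+e_i,\qquad[x_i,x_j]\mapsto1+e_ie_j.
\]
This map is injective, by inspection of the terms of degree $1$ and then of degree $2$. The algebra $C\otimes_{\F\Phi^*}\F H^*$ has the basis $x^ve_S$, contains $H^*$, and satisfies the defining relations of $\Lambda$. Since those relations show that the $x^ve_S$ span $\Lambda$, the two algebras coincide, and $H=H^*$.

We have $[g,h]=1+e(g)e(h)$, because both sides are multiplicative in $g$ and in $h$. The formula for $h^2$ now follows by induction on the length of $h$ from $(gh)^2=g^2h^2[g,h]$ and
\[
(1+v)(1+v')(1+vv')=1+v+v'\qquad(v,v'\in E).
\]
In particular $\rho(g,h)=0$ in $\Lambda$. Conversely, in the quotient of $\F H$ by the $\rho(g,h)$, the element $z(h)=1+h^2$ is central, has square zero, and is additive in $h$. Hence $[g,h]=g^2h^2(gh)^2=1+z(g)z(h)$ there, so the defining relations of $\Lambda$ hold.
\end{proof}

It follows that every endomorphism of $H$ extends to $\Lambda$, and acts on $E\cong H/\Phi$ by the induced linear map. An ideal of $\Lambda$ is \emph{invariant} if it is stable under all these endomorphisms. Let $\fz$ be the invariant ideal generated by $E$. Then $\Phi\subseteq1+\fz$, and $\Lambda/\fz$ is the group algebra of $H/\Phi$.

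\begin{lem}\label{prime}
Every non-zero invariant ideal $\fa$ of $\Lambda$ contains $e_1\cdots e_k$ for some $k$.
\end{lem}

\begin{proof}
Take $0\ne f\in\fa\cap\Lambda_n$ with $n\ge1$, and let $S\subseteq[n]$ be maximal with $e_Sf\ne0$. Then $e_Sf$ is annihilated by $e_1,\dots,e_n$, so it lies in $e_{[n]}\Lambda_n$. The latter is the regular module of the $2$-group $H_n/\Phi_n$, and each of its non-zero submodules contains the unique non-zero fixed vector. Therefore
\[
e_{[n]}(1+x_1)\cdots(1+x_n)\in\fa.
\]
The substitution $x_i\mapsto x_ix_{n+i}^2$ fixes every $e_j$ and replaces $1+x_i$ by $1+x_i+x_ie_{n+i}$. Adding the element to its image thus replaces the factor $1+x_i$ by $x_ie_{n+i}$. After doing this for $i=1,\dots,n$ in turn, we have $e_{[2n]}x_1\cdots x_n\in\fa$, and so $e_{[2n]}\in\fa$.
\end{proof}

Inversion in $H$ fixes each $\rho(g,h)$, so it extends to an anti-automorphism $f\mapsto\bar f$ of $\Lambda$, which is the identity on $C$. Put $\tr f=f+\bar f$.

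\begin{lem}\label{trace}
The kernel of $\tr\colon\Lambda_n\to\Lambda_n$ is $C_n+\tr\Lambda_n$, and $1\notin\tr\Lambda_n$.
\end{lem}

\begin{proof}
Since $(x^v)^{-1}=x^v(1+v)$, we have $\tr(x^vc)=x^v\,vc$ for $c\in C_n$. For $v\ne0$, the kernel and the image of multiplication by $v$ on the exterior algebra $C_n$ coincide. Both claims follow.
\end{proof}

\subsection{Laws of triangular groups}
Write $(h;a,b,c)$ for the matrix in the definition of $G$, and likewise for block matrices of the same shape. Then
\begin{equation}\label{mult}
\begin{split}
(h;a,b,c)(h';a',b',c')&=(hh';\ ah'+a',\ b+hb',\ c+c'+ab'),\\
(h;a,b,c)^{-1}&=(h^{-1};\ -ah^{-1},\ -h^{-1}b,\ ah^{-1}b-c).
\end{split}
\end{equation}
Let $F$ be the absolutely free group on $x_1,x_2,\dots$. By induction on the length of $w\in F$, there are elements $\partial'_iw$, $\partial_iw$, $\partial_{ij}w$ of $\Z F$ such that the value of $w$ at the matrices $(h_i;a_i,b_i,c_i)$ is
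\begin{equation}\label{fox}
\Big(w(h);\ \sum_ia_i\,\partial_i'w(h),\ \sum_i\partial_iw(h)\,b_i,\ \sum_i\epsilon_ic_i+\sum_{i,j}a_i\,\partial_{ij}w(h)\,b_j\Big).
\end{equation}
Here $\epsilon_i$ is the exponent sum of $x_i$ in $w$, and $(h)$ denotes the substitution $x_l\mapsto h_l$. This is a form of the free differential calculus of Fox and Magnus.

For a $\Lambda_n$-module $V$, let $\mathrm{T}(V)$ be the group of all $(h;a,b,c)$ with $h\in H_n$, $a\in V^*$, $b\in V$, $c\in\F$, multiplied according to \eqref{mult}.

\begin{lem}\label{laws}
A word $w$ is a law of $G$ if and only if $w-1$ and all of $\partial'_iw$, $\partial_iw$, $\partial_{ij}w$ vanish in $\Lambda$. Consequently $\mathrm T(V)\in\fV$ for every $\Lambda_n$-module $V$.
\end{lem}

\begin{proof}
For necessity, put $h_l=x_l$ in \eqref{fox}, and let at most one $a_i$ and one $b_j$ be $1$, all other entries being $0$. Conversely, $w=1$ in $\Lambda$ forces the $\epsilon_i$ to be even. An element that vanishes in $\Lambda$ still vanishes after a substitution $x_l\mapsto h_l\in H$. So \eqref{fox} is trivial both in $G$ and in $\mathrm T(V)$.
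\end{proof}

We have $G=N\rtimes H$, where $N$ consists of the elements with $h=1$. The subgroup $Z=\{(1;0,0,c)\}$ is central in $G$. The quotient $N/Z$ is the set of pairs $(a,b)$, and conjugation makes it a $\Lambda$-module. The action and the commutator map $\beta\colon N/Z\times N/Z\to Z$ are given by
\begin{equation}\label{Gform}
f(a,b)=(a\bar f,fb),\qquad\beta\big((a,b),(a',b')\big)=ab'+a'b.
\end{equation}
Thus $G$ is soluble and locally finite. Its exponent is $8$, because $1+h+h^2+h^3$ has square zero and is non-zero for $h=x_1$.

\section{Proof of the Finiteness Theorem}\label{sec:fin}

Our goal in this section is the first half of Theorem~\ref{main}.

\begin{thm}\label{proper}
Every proper subvariety of $\fV$ is finitely based.
\end{thm}

We shall define varieties $\fW_1,\fW_2,\dots$ all of whose subvarieties are finitely based, and show that each proper subvariety of $\fV$ lies in one of them.

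\subsection{The varieties $\fW_k$}
For a group $\Gamma$, let $R=R(\Gamma)$ be the verbal subgroup generated by the values of $x^4$ and $[x^2,y]$. Let $K=K(\Gamma)$ be generated by the elements
\begin{equation}\label{Kgens}
[m,m'],\qquad m^2,\qquad m\cdot{}^{g^2}m\cdot{}^{h^2}m\cdot{}^{(gh)^2}m\qquad(m,m'\in R,\ g,h\in\Gamma).
\end{equation}
It is enough to let $m,m'$ range over the values of $x^4$ and $[x^2,y]$. Indeed, $R$ is abelian modulo the commutators of these values, and the other two expressions are then multiplicative in $m$. So $K$ is the verbal subgroup of a finite set of words. By Lemma~\ref{basis}, every homomorphism $\phi\colon F\to\Gamma$ makes $M(\Gamma):=R/K$ a $\Lambda$-module.

Let $\fW$ be the finitely based variety of those $\Gamma$ in which $K$ is central and of exponent dividing $2$. Then $G\in\fW$, since $R(G)\subseteq N$ and $K(G)\subseteq Z$. For $\Gamma\in\fW$, the commutator induces a bilinear map $\beta\colon M(\Gamma)\times M(\Gamma)\to K$, which is invariant under conjugation. Hence
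\[
\beta(fm,m')=\beta(m,\bar fm')\qquad(f\in\Lambda).
\]
Define $\fW_k\subseteq\fW$ by the further requirement
\begin{equation}\label{Wk}
\beta(m,e_1\cdots e_km')=0\qquad\text{for all $\phi$ and all $m,m'\in M(\Gamma)$.}
\end{equation}
The element $e_im'$ is the class of $[\phi(x_i)^2,m']$. By bilinearity, it suffices to impose \eqref{Wk} on values of $x^4$ and $[x^2,y]$. Thus $\fW_k$ is a finitely based variety.

\begin{prop}\label{specht}
Every subvariety of $\fW_k$ is finitely based.
\end{prop}

\begin{proof}
Let $\Delta$ be free in $\fW_k$ on $x_1,x_2,\dots$. We must prove the ascending chain condition for its fully invariant subgroups. Put $M=M(\Delta)$, and let $K_j$ be the span of $\beta(M,\fz^jM)$. Then $K_0=[R,R]$, and $K_k=1$ by \eqref{Wk}. So
\[
\Delta\supseteq R\supseteq K\supseteq K_0\supseteq K_1\supseteq\cdots\supseteq K_k=1
\]
is a series of fully invariant subgroups. A chain of subgroups stabilizes if it induces a stabilizing chain in each factor of this series. The factor $\Delta/R$ is nilpotent and is covered by Lyndon's theorem that nilpotent varieties are finitely based \cite{Lyndon}. The other factors are vector spaces over $\F$, and we treat them in turn.

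For $\bi=(i,j,l)$ put
\[
m_1(\bi)=x_i^4,\qquad m_2(\bi)=[x_i^2,x_j],\qquad m_3(\bi)=[[x_i,x_j],x_l].
\]
Let $Y$ be a set of indices and $\Delta_Y=\langle x_i:i\in Y\rangle$. Then
\begin{equation}\label{normal}
\text{$R(\Delta_Y)$ is the normal closure in $\Delta_Y$ of the $m_\tau(\bi)$ with $\bi\in Y^3$.}
\end{equation}
Indeed, these elements lie in $R(\Delta_Y)$. Modulo them, $\Delta_Y$ has class at most $2$ and the $x_i^2$ and $[x_i,x_j]$ are central of order dividing $2$, so the quotient lies in $\mathfrak D$.

\smallskip\noindent\emph{The factor $M=R/K$.}
Let $\Omega$ consist of the maps induced by an endomorphism of $\Delta$ followed by multiplication by an element of $\Lambda$. The image in $M$ of $U\cap R$, for $U$ fully invariant, is $\Omega$-stable. We use the marked monomials with $T=[3]$, $r=3$ and $Q=\F^2$. A function $[n]\to Q$ is regarded as a pair $(v,S)$ with $v\in E_n$ and $S\subseteq[n]$, and we put
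\[
\mon{\tau,\bi,(v,S)}=x^ve_S\,m_\tau(\bi).
\]
These elements span $M$ by \eqref{normal}. Order the monomials of length $n$ by declaring those with larger $|S|$ to be smaller, and by breaking ties with the standard ordering.

Let $t$, $t'$, $\iota$ be as in Corollary~\ref{marked}, and let $(v_0,S_0)$ be the part of $t'$ outside the image of $\iota$. Let $\omega$ be a substitution with $x_p\mapsto x_{\iota(p)}$ for $p\le n$, followed by multiplication by $x^{v_0}e_{S_0}$. For $s=(\tau,\bi,(v,S))$ of length $n$, put
\[
s^+=\big(\tau,\ \iota\bi,\ (v_0+\iota v,\ S_0\cup\iota S)\big).
\]
The map $s\mapsto s^+$ is strictly increasing, and $t^+=t'$. The element $x^{v_0}x^{\iota v}$ equals $x^{v_0+\iota v}$ times an element of $C_{n'}$ with constant term $1$. Therefore $\omega\mon s\in\mon{s^+}+L_{<s^+}$, the error terms having larger $|S|$. So $\omega$ witnesses $t\preceq t'$, and Proposition~\ref{acc} applies.

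\smallskip
For the remaining factors, $\Omega$ consists of the maps induced by endomorphisms of $\Delta$. We verify the hypotheses of Proposition~\ref{dupcrit}. Given a duplication $(\iota,\pi)$, let $\sigma$ be an endomorphism with
\[
\sigma(x_p)=\prod_{q\in\pi^{-1}(p)}x_q\qquad(p\le n).
\]
It acts on $E_n$ by $v\mapsto v\circ\pi$, and it maps $R(\Delta_A)$ into $R(\Delta_{\pi^{-1}(A)})$ for $A\subseteq[n]$.

\smallskip\noindent\emph{The factor $K/K_0$.}
Write the abelian group $R/K_0$ additively, as a $\Z H$-module. Its subgroup $K/K_0$ is generated by the elements $\lambda m$, where $\lambda$ is $2$ or one of the $\rho(g,h)\in\Z H$. These $\lambda$ are central in $\Z H$, and $\rho(g,h)$ depends only on $e(g)$ and $e(h)$. As $K$ is central in $\Delta$, the element $\lambda m$ does not change when $m$ is replaced by a conjugate. By \eqref{normal}, $K/K_0$ is spanned by
\[
2\,m_\tau(\bi)\qquad\text{and}\qquad\rho(x^v,x^{v'})\,m_\tau(\bi).
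\]
Index these by marked monomials with $T=[3]\times\{0,1\}$, $r=3$ and $Q=\F^2$, the pair $(v,v')$ being ignored in elements of the first kind. Condition (1) is immediate, and (2) follows from \eqref{normal}.

\smallskip\noindent\emph{The factors $K_j/K_{j+1}$.}
Since $\beta(fm,f'm')=\beta(m,\bar ff'm')$, this factor is spanned by the classes of
\[
\beta\big(m_\tau(\bi),\ x^v\,e_{l_1}\cdots e_{l_j}\,m_{\tau'}(\bi')\big).
\]
Index them by marked monomials with $T=[3]^2$, $r=6+j$, marked tuple $(\bi,\bi',l_1,\dots,l_j)$, and $Q=\F$. The class does not change if $x^v$ is multiplied by an element of $\Phi\subseteq1+\fz$, and this gives (1). For (2), let $A$ be the set of marks and $Y=\pi^{-1}(A)$. Each $\sigma(e_{l_p})$ is a sum of elements $e_q$ with $q\in Y$. By \eqref{normal}, the images of $m_\tau(\bi)$ and $m_{\tau'}(\bi')$ are $\Lambda_{n'}$-linear combinations of elements $m_{\tau''}(\bi'')$ with $\bi''\in Y^3$. Move all the coefficients to the second argument of $\beta$ and reduce their product modulo $\fz$. The result is a sum of monomials with marks in $Y$.
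\end{proof}

\subsection{Proper subvarieties of $\fV$}
The next lemma says that all the data in Lemma~\ref{laws} can be read off from the form $\beta$.

\begin{lem}\label{detect}
Let $\fU\subseteq\fV$ be a variety. Let $\fa$ be the set of $f\in\Lambda$ such that $\beta(m,fm')=0$ for all $\Gamma\in\fU$, all $\phi\colon F\to\Gamma$, and all $m,m'\in M(\Gamma)$. Then $\fa$ is an invariant ideal. If $\fa=0$, then $\fU=\fV$.
\end{lem}

\begin{proof}
The first claim follows from $\beta(m,f'fm')=\beta(\bar f'm,fm')$ and the fact that $\phi$ is arbitrary. Suppose that $\fa=0$, and let $w$ be a law of $\fU$. We check the criterion of Lemma~\ref{laws}. As $w$ acts trivially on each $M(\Gamma)$, we have $w-1\in\fa$. So $w=1$ in $\Lambda$, and the exponent sums of $w$ are even. Below, $y$ and $y'$ are new variables, and when we evaluate in $G$ we put $x_l=(x_l;0,0,0)$.

Fix $i$, and let $u(y)$ be obtained from $w$ by replacing $x_i$ with $yx_i$. The law $u(y)u(1)^{-1}$ of $\fU$ is a product of conjugates ${}^gy^{\pm1}$ with $g\in F$. Let $f\in\Lambda$ be the sum of the elements $g$ that occur. Substituting $y\in R(\Gamma)$ shows that $f$ annihilates $M(\Gamma)$. Hence $f\in\fa$, that is, $f=0$. It follows that $u(y)u(1)^{-1}$ takes a value in $Z$ when evaluated in $G$ at any $y\in N$. For $y=(1;1,1,0)$, formula \eqref{fox} shows that this value has the form $(1;x_i\,\partial_i'w,\partial_iw,*)$. So $\partial_i'w=\partial_iw=0$ in $\Lambda$.

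Now fix $i$ and $j$. Let $u(y,y')$ be obtained from $w$ by replacing $x_i$ with $yx_i$ and $x_j$ with $y'x_j$; if $i=j$, replace $x_i$ with $yy'x_i$. The word
\[
d=u(y,y')\,u(1,y')^{-1}\,u(1,1)\,u(y,1)^{-1}
\]
is a law of $\fU$, and it becomes trivial if $y=1$ or $y'=1$. Let $Y$ and $Y'$ be the groups generated by the $F$-conjugates of $y$ and of $y'$. The normal closure of $\{y,y'\}$ in $F*\langle y,y'\rangle$ is the free product $Y*Y'$, and $d$ lies in the kernel $[Y,Y']$ of $Y*Y'\to Y\times Y'$. Expanding bilinearly, we obtain $f\in\Lambda$, depending only on $d$, such that $d$ takes the value $\beta(y,fy')$ in each of two situations: for $y,y'\in R(\Gamma)$ with $\Gamma\in\fW$, and for $y,y'\in N$ in $G$. From the first, $f\in\fa$, so $f=0$. In the second, take $y=(1;1,0,0)$ and $y'=(1;0,1,0)$. By \eqref{fox} and what has already been proved, the last three factors of $d$ are trivial and the first is $(1;0,0,x_i\,\partial_{ij}w)$. So $\partial_{ij}w=0$ in $\Lambda$. Therefore $w$ is a law of $G$.
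\end{proof}

\begin{proof}[Proof of Theorem~\ref{proper}]
Let $\fU\subsetneq\fV$. By Lemma~\ref{detect} the ideal $\fa$ is non-zero, so by Lemma~\ref{prime} it contains some $e_1\cdots e_k$. This means that $\fU\subseteq\fW_k$, and Proposition~\ref{specht} applies.
\end{proof}

\section{An Infinite Sequence of Laws}\label{sec:inf}

The argument above breaks down for $\fV$ itself, where the number of factors $e_l$ in a central monomial is unbounded. We now show that this is a real obstruction. For $d\ge2$, consider the word
\[
\ell_d=\big[\,{}^g(y^4),\,y\,\big],\qquad\text{where }g=x_1^2x_2^2\cdots x_{d-1}^2.
\]

\begin{thm}\label{nfb}
All the $\ell_d$ are laws of $G$. No variety that contains $G$ and satisfies all the $\ell_d$ is finitely based.
\end{thm}

Together with Theorem~\ref{proper}, this proves Theorem~\ref{main}.

\subsection{Evaluating the laws}
Consider a group $N_1\rtimes H_1$ with $H_1\in\mathfrak D$. Suppose that it has a central subgroup $Z_1\subseteq N_1$ of exponent $2$ such that $N_1/Z_1$ is an elementary abelian $2$-group. Let $\beta$ be the commutator form on $N_1/Z_1$. Substitute elements of this group in $\ell_d$, and write $y=\nu h$ and $g=\nu's$ with $\nu,\nu'\in N_1$ and $h,s\in H_1$. Then $s$ is central in $H_1$, and $s^2=1$. Let $\mu,\mu'$ be the classes of $\nu,\nu'$, and put $n_h=1+h+h^2+h^3$.

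\begin{lem}\label{value}
The value of $\ell_d$ is $\beta\big((1+s)n_h\mu,\ \mu\big)$.
\end{lem}

\begin{proof}
The elements ${}^g(y^4)$ and $[g,y]$ lie in $N_1$. Their classes are $sn_h\mu$ and $(1+s)\mu+(1+h)\mu'$. Since ${}^g(y^4)$ commutes with ${}^gy$, and $y=[g,y]^{-1}\cdot{}^gy$, the value of $\ell_d$ is
\[
\beta\big(sn_h\mu,\ (1+s)\mu+(1+h)\mu'\big).
\]
Now use the invariance of $\beta$, together with $(1+h^{-1})n_h=0$ and $(1+s)s=1+s$.
\end{proof}

In $G$, the element $f=(1+s)n_h$ satisfies $\bar f=f$. By \eqref{Gform}, for $\mu=(a,b)$ we get $\beta(f\mu,\mu)=a\bar fb+afb=0$. This proves the first assertion of Theorem~\ref{nfb}.

\subsection{Groups that violate the laws}
Fix $d\ge5$. Let $\theta\colon\Lambda_d\to\F$ be the coefficient of $e_{[d]}$ in the basis of Lemma~\ref{basis}. It satisfies $\theta(\bar f)=\theta(f)$.

\begin{prop}\label{test}
There is a group $\Gamma_d=N_d\rtimes H_d$, with a central subgroup $\langle\zeta\rangle\subseteq N_d$ of order $2$, such that $N_d/\langle\zeta\rangle\cong\Lambda_d$ as a left $H_d$-module and the commutator form is $\beta(a,b)=\theta(\bar ab)$. The word $\ell_d$ is not a law of $\Gamma_d$.
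\end{prop}

\begin{proof}
Let $J$ be the extraspecial group generated by a central involution $\zeta$ and involutions $m_S$, $S\subseteq[d]$, where $[m_S,m_{S'}]$ equals $\zeta$ if $S'$ is the complement of $S$ and equals $1$ otherwise. Identify $J/\langle\zeta\rangle$ with $C_d$ by $m_S\mapsto e_S$. The commutator form is then $\theta(cc')$. For $A\subseteq[d]$ with $|A|\in\{1,2\}$, define
\[
\alpha_A(\zeta)=\zeta,\qquad\alpha_A(m_S)=\begin{cases}m_S\,m_{S\cup A}&\text{if }S\cap A=\emptyset,\\ m_S&\text{otherwise.}\end{cases}
\]
These images are involutions, since $m_S$ commutes with $m_{S\cup A}$. On $C_d$ the formula induces multiplication by $1+e_A$, which preserves $\theta(cc')$ because $(1+e_A)^2=1$. So $\alpha_A$ is an endomorphism of $J$.

Fix $S$, $A$ and $A'$. As $d\ge5$, no two sets between $S$ and $S\cup A\cup A'$ are complementary. The corresponding generators therefore generate an elementary abelian group, which embeds in $C_d$ and is stable under $\alpha_A$ and $\alpha_{A'}$. Computing in $C_d$, we see that the $\alpha_A$ commute and have square $1$. Hence
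\[
x_i^2\mapsto\alpha_{\{i\}},\qquad[x_i,x_j]\mapsto\alpha_{\{i,j\}}
\]
defines an action of $\Phi_d$ on $J$ that lifts its action on $C_d$ by multiplication.

Induce this action to $H_d$. That is, form the direct product of copies ${}^{x^v}\!J$, $v\in E_d$, which $H_d$ permutes according to its action on $H_d/\Phi_d$. Let $N_d$ be the central product obtained by identifying all the copies of $\zeta$. Then
\[
N_d/\langle\zeta\rangle=\bigoplus_vx^vC_d=\Lambda_d.
\]
Different summands are orthogonal for $\beta$, and $\beta(x^vc,x^vc')=\theta(cc')$. So $\beta(a,b)=\theta(\bar ab)$.

Finally, apply Lemma~\ref{value} with $\mu=1$, $h=x_d$ and $s=x_1^2\cdots x_{d-1}^2$. We have $n_h=(1+x_d)e_d$ and $s=\prod_{i<d}(1+e_i)$. Hence $\theta((1+s)n_h)=1$, and $\ell_d$ takes the value $\zeta$.
\end{proof}

\begin{prop}\label{local}
If $n<d$, then every $n$-generator subgroup of $\Gamma_d$ belongs to $\fV$.
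\end{prop}

\begin{proof}
Let the generators be $\nu_ih_i$ with $\nu_i\in N_d$ and $h_i\in H_d$, and let $\mu_i\in\Lambda_d$ be the class of $\nu_i$. Let $\psi\colon\Lambda_n\to\Lambda_d$ be induced by $x_i\mapsto h_i$. Take the free $\Lambda_n$-module $V$ with basis $t_1,\dots,t_n$, and map it to $\Lambda_d$ by $ft_i\mapsto\psi(f)\mu_i$. The fiber product $\tilde N=V\times_{\Lambda_d}N_d$ is a central extension of $V$ by $\langle\zeta\rangle$, on which $H_n$ acts diagonally. The image of the natural homomorphism $\tilde N\rtimes H_n\to\Gamma_d$ contains our subgroup. By Lemma~\ref{laws}, it suffices to embed $\tilde N\rtimes H_n$ in $\mathrm T(V)$.

Squaring in $\tilde N$ gives an $H_n$-invariant quadratic form $q\colon V\to\F$. Its polarization is the pullback $\tilde\beta$ of $\beta$. We claim that
\begin{equation}\label{B}
q(\xi)=B(\xi,\xi)\quad\text{for some $H_n$-invariant bilinear form $B$ on $V$.}
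\end{equation}
Consider the linear form $\theta_i(f)=\tilde\beta(t_i,ft_i)$ on $\Lambda_n$. It vanishes on $\tr\Lambda_n$, because $\tilde\beta$ is symmetric and invariant. It also vanishes on $C_n$. To see this, let $c\in C_n$ and $c'=\psi(c)$. Then $c'\in C_d$ has degree at most $n<d$. The bilinear form $\beta(a,c'b)$ is symmetric, so $a\mapsto\beta(a,c'a)$ is additive. On a basis element $a=x^ve_S$ it takes the value $\theta(c'e_S^2)$. This is zero, since $e_S^2=0$ for $S\ne\emptyset$ and $\theta(c')=0$. In particular $\theta_i(c)=\beta(\mu_i,c'\mu_i)=0$.

By Lemma~\ref{trace}, there is therefore a linear form $\eta_i$ on $\Lambda_n$ with
\[
\eta_i(\tr f)=\theta_i(f),\qquad\eta_i(1)=q(t_i).
\]
Define an invariant bilinear form by
\[
B(at_i,bt_j)=\begin{cases}\tilde\beta(at_i,bt_j)&\text{if }i<j,\\ \eta_i(\bar ab)&\text{if }i=j,\\ 0&\text{if }i>j.\end{cases}
\]
Then $B(\xi,\xi')+B(\xi',\xi)=\tilde\beta(\xi,\xi')$. So $q(\xi)+B(\xi,\xi)$ is additive in $\xi$. It vanishes on the elements $ht_i$, $h\in H_n$, which span $V$. This proves \eqref{B}.

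A central extension of an elementary abelian $2$-group by a group of order $2$ is determined by its squaring map. Hence there is a section $\kappa\colon V\to\tilde N$ with
\[
\kappa(\xi)\kappa(\xi')=\kappa(\xi+\xi')\,\zeta^{B(\xi,\xi')}.
\]
For $h\in H_n$ define $\lambda_h\colon V\to\F$ by ${}^h\kappa(\xi)=\kappa(h\xi)\,\zeta^{\lambda_h(\xi)}$. Since $B$ is invariant, $\lambda_h$ is linear. Also $\lambda_{hh'}=\lambda_hh'+\lambda_{h'}$. By \eqref{mult}, the assignments
\[
\kappa(\xi)\zeta^c\mapsto\big(1;B(\xi,\cdot),\xi,c\big),\qquad h\mapsto(h;\lambda_h,0,0)
\]
define homomorphisms from $\tilde N$ and from $H_n$ to $\mathrm T(V)$. They are compatible with the action: the products corresponding to $h\cdot\kappa(\xi)\zeta^c$ and to ${}^h(\kappa(\xi)\zeta^c)\cdot h$ both equal
\[
\big(h;\ \lambda_h+B(\xi,\cdot),\ h\xi,\ c+\lambda_h(\xi)\big).
\]
This formula also shows that the resulting homomorphism $\tilde N\rtimes H_n\to\mathrm T(V)$ is injective.
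\end{proof}

\begin{proof}[Proof of Theorem~\ref{nfb}]
Suppose that a variety $\fU\supseteq\fV$ is defined by laws in at most $n$ variables, and take $d>\max(n,4)$. By Proposition~\ref{local}, $\Gamma_d\in\fU$. By Proposition~\ref{test}, $\ell_d$ is not a law of $\fU$.
\end{proof}

\section{A Polycyclic Example}

By Theorem~\ref{nfb}, to prove Theorem~\ref{poly} it is enough to show that $P$ satisfies all the $\ell_d$ and that $G$ lies in the variety generated by $P$. The second point rests on the following lemma.

\begin{lem}\label{integral}
If $f\in\Z H$ is sent to the zero matrix by every homomorphism $\phi\colon H\to D_8\subseteq GL_2(\Z)$, then $f$ vanishes in $\Lambda$.
\end{lem}

\begin{proof}
Write $f=\sum_vx^vf_v$ with $f_v\in\Z\Phi$. Multiplying $\phi$ by a character $H\to\{\pm1\}$ gives another homomorphism to $D_8$, which agrees with $\phi$ on $\Phi$. By orthogonality of characters, $\phi(f_v)=0$ for all $v$ and $\phi$. We may thus assume that $f=\sum_{s\in\Phi}c_ss$ with $c_s\in\Z$.

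Identify $s=\prod_ix_i^{2s_{ii}}\prod_{i<j}[x_i,x_j]^{s_{ij}}$ with the symmetric matrix $(s_{ij})$ over $\F$. For a finite set $S$ of indices, let $s_S$ be its principal submatrix on $S$. Given $u,u'\in\F^S$, extended by zero, consider the homomorphism
\[
x_i\mapsto\begin{pmatrix}1&0\\0&-1\end{pmatrix}^{u_i}\begin{pmatrix}0&1\\1&0\end{pmatrix}^{u_i'}.
\]
It sends $s$ to the scalar $(-1)^{u^{\mathsf T}s_Su'}$. Summing the equations $\phi(f)=0$ over all $u,u'$ and dividing by $2^{|S|}$, we get
\[
\sum_sc_s\,|\ker s_S|=0,\qquad\text{hence}\qquad\sum_sc_s\det s_S=0\ \text{ in }\F.
\]
In the expansion of the determinant of a symmetric matrix over $\F$, the terms of a permutation and of its inverse cancel unless the two coincide. Since $s_{ij}^2=s_{ij}$, it follows that $\det s_S$ is the coefficient of $e_S$ in
\[
\prod_i(1+s_{ii}e_i)\prod_{i<j}(1+s_{ij}e_ie_j),
\]
which is the image of $s$ in $\Lambda$. So every coefficient of the image of $f$ is zero.
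\end{proof}

\begin{proof}[Proof of Theorem~\ref{poly}]
Let $w$ be a law of $P$. By \eqref{fox}, the elements $w-1$, $\partial'_iw$, $\partial_iw$ and $\partial_{ij}w$ are sent to zero by every homomorphism $F\to D_8$. They vanish in $\Lambda$ by Lemma~\ref{integral}, so $w$ is a law of $G$ by Lemma~\ref{laws}. Thus the variety generated by $P$ contains $G$.

For $y\in P$, the element $y^4$ has middle block $1$. A product of squares $g\in P$ has middle block $\pm1$. Hence ${}^g(y^4)$ equals $y^{\pm4}$ times a central element, and so it commutes with $y$. Therefore $P$ satisfies every $\ell_d$, and Theorem~\ref{nfb} completes the proof.
\end{proof}

Both of our examples depend on a non-trivial commutator form. This leaves the following case undecided.

\begin{question}
Do the laws of every finitely generated abelian-by-finite group have a finite basis?
\end{question}

\begin{thebibliography}{99}

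\bibitem{Adian} S. I. Adian, \emph{Infinite irreducible systems of group identities}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{34} (1970).

\bibitem{AMM} E. Aichinger, P. Mayr and R. McKenzie, \emph{On the number of finite algebraic structures}, J. Eur. Math. Soc. \textbf{16} (2014).

\bibitem{AH} M. Aschenbrenner and C. J. Hillar, \emph{Finite generation of symmetric ideals}, Trans. Amer. Math. Soc. \textbf{359} (2007).

\bibitem{Bryant} R. M. Bryant, \emph{Some infinitely based varieties of groups}, J. Austral. Math. Soc. \textbf{16} (1973).

\bibitem{BN} R. M. Bryant and M. F. Newman, \emph{Some finitely based varieties of groups}, Proc. London Math. Soc. (3) \textbf{28} (1974).

\bibitem{Cohen} D. E. Cohen, \emph{On the laws of a metabelian variety}, J. Algebra \textbf{5} (1967).

\bibitem{Drensky} V. Drensky, \emph{Finite basis problem for varieties of algebraic systems}, arXiv:2602.18805.

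\bibitem{GK1} C. K. Gupta and A. N. Krasil'nikov, \emph{A solution of a problem of Plotkin and Vovsi and an application to varieties of groups}, J. Austral. Math. Soc. Ser. A \textbf{67} (1999).

\bibitem{GK2} C. K. Gupta and A. N. Krasilnikov, \emph{A just non-finitely based variety of bigroups}, Comm. Algebra \textbf{29} (2001).

\bibitem{GK3} C. K. Gupta and A. N. Krasilnikov, \emph{The finite basis question for varieties of groups---some recent results}, Illinois J. Math. \textbf{47} (2003).

\bibitem{Higman} G. Higman, \emph{Ordering by divisibility in abstract algebras}, Proc. London Math. Soc. (3) \textbf{2} (1952).

\bibitem{Jackson} M. Jackson, \emph{Finiteness properties of varieties and the restriction to finite algebras}, Semigroup Forum \textbf{70} (2005).

\bibitem{Kourovka} E. I. Khukhro and V. D. Mazurov (eds.), \emph{Unsolved problems in group theory. The Kourovka Notebook}, arXiv:1401.0300.

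\bibitem{Kleiman} Yu. G. Kleiman, \emph{On a basis of the product of varieties of groups}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{37} (1973).

\bibitem{Kozh} P. A. Kozhevnikov, \emph{On nonfinitely based varieties of groups of large prime exponent}, Comm. Algebra \textbf{40} (2012).

\bibitem{Kras} A. N. Krasil'nikov, \emph{The identities of a group with nilpotent commutator subgroup are finitely based}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{54} (1990).

\bibitem{Lyndon} R. C. Lyndon, \emph{Two notes on nilpotent groups}, Proc. Amer. Math. Soc. \textbf{3} (1952).

\bibitem{Newman} M. F. Newman, \emph{Just non-finitely-based varieties of groups}, Bull. Austral. Math. Soc. \textbf{4} (1971).

\bibitem{OP} S. Oates and M. B. Powell, \emph{Identical relations in finite groups}, J. Algebra \textbf{1} (1964).

\bibitem{Olsh} A. Yu. Olshanskii, \emph{On the problem of a finite basis of identities in groups}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{34} (1970).

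\bibitem{SS} S. V Sam and A. Snowden, \emph{Gr\"obner methods for representations of combinatorial categories}, J. Amer. Math. Soc. \textbf{30} (2017).

\bibitem{VL1} M. R. Vaughan-Lee, \emph{Uncountably many varieties of groups}, Bull. London Math. Soc. \textbf{2} (1970).

\bibitem{VL2} M. R. Vaughan-Lee, \emph{Varieties of Lie algebras}, Quart. J. Math. Oxford Ser. (2) \textbf{21} (1970).

\end{thebibliography}

\end{document}
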